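\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

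\title[Enriques surfaces and intersections of quadrics]{Moduli spaces of sheaves on Enriques surfaces and intersections of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hilbert schemes of points and Sacc\`a's relative compactified Jacobians on a general Enriques surface are birational to free quotients of complete intersections of quadrics. The two series form a tower, in which each member is birational to a half-fiber of a Calabi--Yau pencil on the next. In dimension at least ten we determine the movable cone and all fibrations, and we classify the compactified Jacobians up to birational equivalence.
\end{abstract}

\maketitle

\section*{Introduction}

Moduli spaces of stable sheaves on a K3 surface are hyperk\"ahler manifolds, and Bayer and Macr\`i \cite{BM2} showed how to read their birational geometry from the Mukai lattice. An Enriques surface $T$ produces Calabi--Yau manifolds instead. Oguiso and Schr\"oer \cite{OS} proved that the Hilbert scheme $T^{[g]}$ has a canonical bundle of order two and a Calabi--Yau universal cover. Sacc\`a \cite{Sa} proved that the relative compactified Jacobian $N_C$ of a genus $g$ linear system $|C|$ is itself a Calabi--Yau manifold, of dimension $2g-1$. She asked for a principle behind this dependence on the parity of the dimension, and for the geometry of the Abel--Jacobi maps which relate the Jacobians to $T^{[g-1]}$ and $T^{[g]}$.

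In this paper we find equations for birational models of all these manifolds, we take up both questions, and we determine the birational geometry from dimension ten on.

We assume that $T$ is general, meaning that its K3 cover $S$ has Picard number ten. Let $v$ be a Mukai vector with $v^2>0$ whose pullback to $S$ is primitive. Let $M$ be the moduli space of stable sheaves or complexes with Mukai vector $v$ and fixed determinant, for a generic stability condition. It is a projective manifold of dimension $n=v^2+1$, and it maps to the hyperk\"ahler moduli space $X$ on $S$. Examples are $T^{[g]}$, and $N_C$ when the Euler characteristic $\chi$ is nonzero and $2\chi$ is prime to the divisibility of $C$. The main results are collected in the following statement.

\begin{thmintro}
Let $T$, $v$ and $M$ be as above.
\begin{enumerate}
\item The universal cover of $M$ is birational to a complete intersection of $n+1$ quadrics
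\[
Q=\{\,q_j(a_0,\dots,a_n)=q'_j(b_0,\dots,b_n),\quad j=0,\dots,n\,\}\subset \P^{2n+1}
\]
with canonical singularities. The manifold $M$ is birational to the quotient of $Q$ by the free involution $(a,b)\mapsto(a,-b)$.
\item If $n\ge4$, some minimal model of $M$ is fibered over $\P^1$ in varieties with trivial canonical bundle, with two double fibers whose reductions are birational to moduli spaces of dimension $n-1$. For $M=N_C$ both are birational to $T^{[g-1]}$. For $M=T^{[g]}$ one can obtain $N_C$ and $N_{C+K_T}$, for any genus $g$ class $C$ which is not numerically divisible by two.
\item If $n\ge10$, the closed movable cone of $M$ is generated in $v^\perp_\R$ by the closed movable cone of $X$ and the classes of square $-1$ that define its walls. Every rational class in it is semiample on a minimal model. Up to Stein factorization, every fibration of a minimal model is a product of pencils as in $(2)$ or comes from a Lagrangian fibration on a birational model of $X$.
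\item If $g\ge6$, the relative compactified Jacobians of two genus $g$ linear systems $|C|$ on $T$ and $|C'|$ on $T'$ are birational if and only if there is an isomorphism $\varphi\colon T\to T'$ with $C-\varphi^*C'\in2\Pic(T)$.
\end{enumerate}
\end{thmintro}

By (1), these Calabi--Yau manifolds are birational to mild degenerations of smooth complete intersections. The involution multiplies the residue form on $Q$ by $(-1)^{n+1}$, which explains the parity. The values of $\pi_1(M)$ and $h^{p,0}(M)$ follow as well (Corollary \ref{parity}). The pencils in (2) generalize the elliptic pencils of $T$. Their half-fibers are theta divisors, and this is how the Abel--Jacobi maps enter (Remark \ref{AJ}). These divisors move although their classes have negative square, so the movable cone extends beyond the positive cone, in contrast with the K3 case. By (4), a very general $T$ carries at least $496$ birationally distinct compactified Jacobians in each genus $g\ge6$. We do not determine the movable cone in dimension below ten.

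The case $n=2$ of (1) is a theorem of Cossec \cite{Co} and Verra \cite{Ve}; see also \cite{Li}. The moduli spaces were studied by Nuer \cite{Nu} and Yoshioka \cite{Yo}. Beckmann \cite{Bec} and Nuer--Yoshioka \cite{NY} proved that their birational class does not depend on the stability condition, reduced them to Hilbert schemes and compactified Jacobians, and computed $\pi_1$, the canonical bundle and $h^{p,0}$. Nuer and Yoshioka also classified the walls. They sought an analogue of the theorem of Bayer and Macr\`i that wall-crossing gives all minimal models, and found a possible counterexample. Part (3) describes what lies beyond wall-crossing. Our proofs use their dimension counts, the spectral cover construction \cite{FMW}, and a Brill--Noether stratification modeled on \cite{Ma1}. Calabi--Yau threefolds with an Enriques surface as a half-fiber appear in \cite{BN}.

\section{Preliminaries}

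\subsection{Set up and notation}
We work over $\C$, and $\NS$ denotes line bundles modulo numerical equivalence. Let $f\colon S\to T$ be the K3 cover, $\iota$ its involution, and $\omega=\mc O(K)$ the canonical bundle of $T$. We always assume that $\NS(S)=f^*\NS(T)$. Then neither surface contains a smooth rational curve. On the Mukai lattice of $S$, the involution acts as $+1$ on the algebraic part $\Lambda_S$ and as $-1$ on its orthogonal complement.

The Mukai lattice $\Lambda$ of $T$ consists of the vectors $(r,c,s/2)$ with $c\in\NS(T)$ and integers $r\equiv s \bmod 2$. The pairing is $-\chi$, so that the square is $c^2-rs$. This lattice is odd and unimodular, of signature $(2,10)$. The map $f^*(r,c,s/2)=(r,f^*c,s)$ doubles the pairing, and its image contains every class of square $-2$ in $\Lambda_S$.

Let $p=(0,0,1)$ be the class of a point. A primitive class $a\in\Lambda$ is \emph{characteristic} if $a\equiv p\bmod2\Lambda$. In this case $(a,x)\equiv x^2\bmod2$ for all $x$, and $f^*a$ is twice a primitive class. The other primitive classes are \emph{ordinary}; they are those for which $f^*a$ is primitive. A class of square $-1$ is \emph{exceptional}. Throughout, $v$ is an ordinary class and
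\[
d=v^2>0,\qquad n=d+1.
\]

\subsection{Some facts about moduli spaces}
We use the following results of \cite{Br,MMS,BM1,Nu,Yo,NY}. They are reviewed in \cite[\S\S1 and 3]{NY}.

(A) The distinguished components $\Stab^\dagger(T)$ and $\Stab^\dagger(S)$ are identified, in such a way that $F$ is semistable if and only if $f^*F$ is. Write the central charge as $Z=(\Omega,\cdot)$. Let $\mc P^+$ be the distinguished component of the set of $\Omega\in\Lambda_\C$ whose real and imaginary parts span a positive plane. Then $\sigma\mapsto\Omega$ is a covering of the complement in $\mc P^+$ of the hyperplanes orthogonal to exceptional classes. An exceptional object $E$ defines an autoequivalence $\mathsf R_E$, which acts on $K(T)$ by the involution
\[
x\mapsto x-\chi(E,x)\,([E]+[E\otimes\omega]).
\]
The group generated by the $\mathsf R_E^2$ moves any $\sigma$ into the closure of the geometric chamber.

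(B) Let $a=ma_0$ with $a_0$ primitive and $m>0$, and let $\sigma$ be generic for $a$. The stack $\mc M_\sigma(a)$ of semistable objects is nonempty if and only if $a_0^2\ge-1$. Its dimension is at most $a^2+\eta(a)$, where
\[
\eta(a)=\begin{cases}
0& \text{if } a_0^2>0,\\
m& \text{if } a_0 \text{ is isotropic and characteristic},\\
\lfloor m/2\rfloor& \text{if } a_0\text{ is isotropic and ordinary},\\
\lfloor m^2/2\rfloor& \text{if } a_0^2=-1.
\end{cases}
\]
In the last case the semistable objects are direct sums of two stable objects $E$ and $E\otimes\omega$ of class $a_0$. In particular, the class of any stable object has square at least $-1$.

(C) Let $a$ be primitive with $a^2>0$, let $\sigma$ be generic, and let $L$ be either of the two line bundles with class $c_1(a)$. The moduli space $M_\sigma(a,L)$ of stable objects with determinant $L$ is irreducible and projective of dimension $a^2+1$. Its general point $G$ satisfies $G\not\cong G\otimes\omega$. Its birational class is independent of $\sigma$ \cite[Thm.~1.1]{NY}. Moduli spaces of sheaves for a generic polarization are special cases.

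(D) The space $M=M_\sigma(v,L)$ is smooth with torsion canonical bundle. The moduli space $X_\sigma$ of stable objects of class $f^*v$ on $S$ is a projective hyperk\"ahler manifold of K3$^{[n]}$-type. Pullback makes $M_\sigma(v,L)\sqcup M_\sigma(v,L+K)$ an \'etale double cover of $\Fix(\iota)\subset X_\sigma$.

(E) Let $\mc E$ be a universal object. For $x\in K(T)$ orthogonal to $v$, let $\theta(x)\in\Pic(M)$ be the inverse of the determinant of $R\Hom(x,\mc E)$. If $d\ge3$, then $\theta$ is an isomorphism \cite[Cor.~1.4]{NY}. In particular it identifies $v^\perp_\R$ with $N^1(M)_\R$. If $Z(v)$ is real and negative, then $\theta(\operatorname{Im}\Omega)$ is ample. For such a stability condition on the boundary of the chamber this class is nef, and it vanishes exactly on the curves whose general points are S-equivalent.

\subsection{Reduction to rank at most two}
For $x\in K(T)$ of even rank set
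\[
\lambda(x)=\det x+\tfrac{1}{2}\rk(x)\,K\ \in\ \Pic(T)/2\Pic(T).
\]
This class is unchanged by shifts, duals, tensor products with line bundles, and the functors $\mathsf R_E$. For a sheaf in $N_C$ it equals $C$. On triples $(r,c,s)$, tensoring by $\mc O(D)$ and the functor $\mathsf R_{\mc O}$ act as the \emph{twist} and the \emph{swap}
\[
(r,c,s)\mapsto(r,\ c+rD,\ s+2c\cdot D+rD^2),\qquad (r,c,s)\mapsto(-s,c,-r).
\]
Reductions of the following kind are well known (see \cite{Yo,NY}). We include a proof because we need to keep track of $\lambda$.

\begin{lemma}\label{reduction}
Let $(r,c,s)$ be a primitive element of $\Z\oplus\NS(T)\oplus\Z$. By twists and swaps one can reach $r=2$ if $r$ and $s$ are both even, and $r=1$ otherwise.
\end{lemma}
\begin{proof}
We may assume $r\ne0$. Let $m=\gcd(r,c)$. After a twist, $c$ is $m$ times a primitive class, and $s$ is prime to $m$. Swapping if $m>1$, we may assume $\gcd(r,c)=1$.

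Write $\NS(T)=U\oplus E_8(-1)$, with standard basis $y_1,y_2$ of $U$. The isotropic vectors $e(x)=y_1+x-\frac{x^2}{2}y_2$, for $x\in E_8(-1)$, generate $\NS(T)$. By the Chinese remainder theorem, $c\cdot e(x)$ is prime to $r$ for some $x$. Change the decomposition so that this vector is $y_2$. Modulo $r$, the function $c\cdot e(x)$ is now a constant plus a unit times $(x-x_0)^2/2$. Since $E_8$ represents every positive even integer, this function takes all values.

Hence, after a twist, $c\cdot e=1$ for some isotropic $e$. Twisting by $te$ adds $2t$ to $s$ and preserves $c\cdot e$. So we can make $s$ equal to $-1$ or $-2$, and swap. If we arrive at $r=2$ with $s$ odd, we repeat this last step.
\end{proof}

\begin{cor}\label{birclass}
The birational class of $M_\sigma(v,L)$ depends only on $d$ if $d$ is odd, and only on $d$ and $\lambda$ if $d$ is even.
\end{cor}
\begin{proof}
By (C) and the lemma we may assume that the rank is one or two. Two such classes in $K(T)$ with the same invariants differ by tensoring with a line bundle.
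\end{proof}

\section{The universal cover}

In this section we prove the following theorem. The idea is to pass to bundles of rank $n+1$, whose spectral curves are hyperelliptic.

\begin{thm}\label{quadrics}
Let $M=M_\sigma(v,L)$. There is an irreducible complete intersection $Q\subset\P^{2n+1}$ of $n+1$ quadrics $q_j(a)=q_j'(b)$, with canonical singularities, on which $(a,b)\mapsto(a,-b)$ acts freely and whose quotient $\ov Q$ is birational to $M$.
\end{thm}

\subsection{The Jacobian surface}
Consider an elliptic pencil on $T$ with half-fibers $e_1,e_2$ of class $e$, and set $z=(0,e,0)$. It induces a genus one fibration $\rho\colon S\to\P^1$ with irreducible fibers. The involution $\iota$ has two fixed points on the base, with fibers $f^{-1}(e_1)$ and $f^{-1}(e_2)$. It acts freely on these fibers, so they are smooth and it acts by translations.

Let $\rho'\colon S'\to\P^1$ be the degree zero relative compactified Jacobian. It is the K3 surface parametrizing stable sheaves of class $f^*z$. The induced involution $\iota'$ has fixed locus $B_1\sqcup B_2$, where $B_i=\Pic^0(f^{-1}(e_i))$. Thus $\pi\colon S'\to J=S'/\iota'$ is a double cover of a rational elliptic surface with irreducible fibers, branched along the two fibers $B_1,B_2\in|-K_J|$. Pullback gives \'etale double covers
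\[
A_i:=\Pic^0(e_i)\longrightarrow B_i .
\]

The twisted universal sheaf gives an equivalence $\Phi\colon D^b(S',\alpha)\to D^b(S)$, linear over $\P^1$ \cite{Ca}. It identifies $\NS(S')$ with $(f^*z)^\perp/\Z f^*z$. The lattice $\NS(J)$ is generated by sections, whose pullbacks have square $-2$. Hence $\pi^*\NS(J)\subset f^*(z^\perp/\Z z)$. Both are unimodular lattices of rank ten with the form doubled, so
\[
\NS(J)=z^\perp/\Z z .
\]
The rank of a class in $z^\perp$ is its degree on the fibers of $J$, so $K_J$ corresponds to $p$.

\begin{lemma}\label{model}
One can choose the pencil, and an ordinary class $v_1\in z^\perp$ of square $d$ and rank $n+1$ with nef image $\Gamma\in\NS(J)$, so that $M$ is birational to $M_H(v_1,L_1)$ for one of the two determinants $L_1$ and every generic polarization $H$.
\end{lemma}
\begin{proof}
Start with any pencil. Contract $J$ to $\mathbb F_0$ or $\mathbb F_1$, according to the parity of $d$, and let $\Gamma$ be the pullback of a section of self-intersection $d$. It is primitive and nef, and $-K_J\cdot\Gamma=d+2=n+1$. Let $v_1=(n+1,c,s/2)$ be a lift. If $d$ is odd we conclude by Corollary \ref{birclass}.

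If $d$ is even, we may assume $c\notin2\NS(T)$ by adding $z$ if necessary. Then $v_1$ is ordinary and $c^2\equiv d\bmod4$. The group of isometries of $\NS(T)$ preserving the positive cone is transitive on the nonzero classes modulo $2$ with given square modulo $4$ \cite{BP}. Such an isometry takes $e$ to another half-fiber class. It induces an isometry between the lattices of the two Jacobian surfaces which preserves the canonical class. So it preserves the classes of sections, which are the only negative curves, and $\Gamma$ remains nef. We can therefore arrange that $c\equiv c_1(v)\bmod2$. One of the two determinants then has the same $\lambda$ as $M$.
\end{proof}

\subsection{Spectral curves}
Since $\Gamma$ is nef and $-K_J\cdot\Gamma\ge2$, the system $|\Gamma|$ is base point free and $h^0(\Gamma)=\chi(\Gamma)=n+1$ \cite[Thm.~III.1]{Ha}. As $(\Gamma-B_i)\cdot\Gamma=-2$, restriction is injective and gives isomorphisms
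\begin{equation}\label{restr}
H^0(J,\mc O(\Gamma))\cong H^0(B_i,\mc O(\Gamma)).
\end{equation}
Let $\mc U\subset|\Gamma|$ be the open set of smooth curves which are transverse to $B_1\cup B_2$ and miss the singular points of the fibers. For $t\in\mc U$ the curve $\Gamma_t$ is rational. Its preimage $\wt\Gamma_t\subset S'$ is a double cover with $2n+2$ branch points, so it has genus $n$.

The $\alpha$-twisted line bundles $\mc N$ on $\wt\Gamma_t$ for which $V=\Phi(\mc N)$ has class $f^*v_1$ form a torsor under $\Jac(\wt\Gamma_t)$. Each such $V$ is a vector bundle. On a fiber where $\wt\Gamma_t\to\P^1$ is unramified, it is the direct sum of the $n+1$ distinct line bundles parametrized by the points of $\wt\Gamma_t$. Monodromy permutes them transitively, so every nonzero subsheaf of smaller rank has negative degree on the fibers. Hence $V$ is slope stable for polarizations close enough to the fiber class (cf.\ \cite[\S5.3]{HL}). Fix a generic polarization $H$ on $T$ for which this holds.

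We say that $F\in M_H(v_1,L_1)$ \emph{lies over} $t$ if $f^*F$ is one of these bundles. The summands of $f^*F$ on $f^{-1}(e_i)$ are distinct and $\iota$-invariant, so $F|_{e_i}$ is a sum of line bundles as well. They form a divisor $Z_i(F)$ on $A_i$ which lifts $\Gamma_t\cap B_i$. The sum of its points in the group $A_i$ is $L_1|_{e_i}$. Therefore $Z_i(F)$ belongs to a complete linear system $|\mc L_i|\cong\P^n$ which depends only on $L_1$.

\begin{prop}\label{lifts}
For each $t\in\mc U$ and each of the two determinants, $F\mapsto(Z_1(F),Z_2(F))$ is a bijection from the bundles lying over $t$ to the pairs in $|\mc L_1|\times|\mc L_2|$ that lift $(\Gamma_t\cap B_1,\Gamma_t\cap B_2)$. There are $2^{2n}$ such pairs.
\end{prop}
\begin{proof}
Let $F,F'$ lie over $t$, with pullbacks $V=\Phi(\mc N)$ and $V'=\Phi(\mc N')$. Then $N=\mc N^{-1}\otimes\mc N'$ is an ordinary line bundle of degree zero. As $\Phi$ is linear over $\P^1$,
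\[
\rho_*\mc Hom(V,V)=\rho'_*\mc O_{\wt\Gamma_t},\qquad \rho_*\mc Hom(V,V')=\rho'_*N .
\]
The action of $\iota$ on the first sheaf is given by $\iota'$, and its action on the second is a linearization of $N$. The fiber of $N$ at a point of $\wt\Gamma_t\cap B_i$ is the space of maps between the corresponding summands of $V$ and $V'$ on $f^{-1}(e_i)$. If $Z_i(F)=Z_i(F')$ for $i=1,2$, all these maps come from $e_1$ and $e_2$. So the involution acts trivially on the fibers of $N$ at its fixed points, and $N$ descends to a line bundle of degree zero on $\Gamma_t\cong\P^1$. A section of this bundle gives a nonzero invariant map $V\to V'$, whence $F\cong F'$. This proves injectivity.

The equivalence $\Phi^{-1}\iota^*\Phi$ acts on skyscraper sheaves by $\iota'$. So it acts on the torsor above by an affine map with linear part $-1$, which has $2^{2n}$ fixed points. Each invariant stable bundle descends to $T$ in exactly two ways. Thus $2^{2n+1}$ bundles lie over $t$, counting both determinants. On the other hand, changing the lift of one point of $\Gamma_t\cap B_i$ changes the sum in $A_i$. So at most half of the $2^{n+1}$ lifts lie in $|\mc L_i|$, and there are at most $2^{2n}$ pairs for each determinant. Equality must hold.
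\end{proof}

\subsection{The norm map and the proof of the theorem}
\begin{proof}[Proof of Theorem \ref{quadrics}]
By Proposition \ref{lifts}, the norm of $\mc L_i$ is $\mc O_{B_i}(\Gamma)$. Using \eqref{restr}, the norm of sections is a quadratic map
\[
\Nm_i\colon H^0(A_i,\mc L_i)\longrightarrow H^0(J,\mc O(\Gamma))
\]
between spaces of dimension $n+1$, which vanishes only at the origin. Set
\[
Q=\{[a:b]\ :\ \Nm_1(a)=\Nm_2(b)\}\subset\P^{2n+1}.
\]
Neither $a$ nor $b$ vanishes on $Q$. So the involution is free, and the common value of the norms defines a finite morphism $Q\to|\Gamma|$. It follows that $Q$ is a complete intersection and that each of its components dominates $|\Gamma|$. The norm maps are \'etale over sections with simple zeros, so $Q$ is smooth over $\mc U$ and hence reduced.

The points of $\ov Q$ over $t\in\mc U$ are the pairs in Proposition \ref{lifts}. We obtain an algebraic bijection between a dense open subset of $\ov Q$ and a constructible subset of $M_H(v_1,L_1)$. The latter variety is irreducible of dimension $n$. Hence $\ov Q$ is irreducible and birational to $M$.

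The variety $\ov Q$ is Gorenstein, with numerically trivial dualizing sheaf. Let $W$ be a relative minimal model of a resolution of its normalization \cite{BCHM}, and write the pullback of $K_{\ov Q}$ as $K_W+E$. The pushforward of $E$ is the conductor, so $E\ge0$ by the negativity lemma. Since $W$ is terminal and birational to $M$, the class $K_W\equiv-E$ is pseudoeffective. Therefore $E=0$. Thus $\ov Q$ is normal with canonical singularities, and so is $Q$. Being connected, $Q$ is irreducible.
\end{proof}

We recover the following results of \cite{OS,Sa,Bec,NY} in all dimensions at once.

\begin{cor}\label{parity}
We have $\pi_1(M)=\Z/2$. The universal cover is birational to $Q$ and has $h^{j,0}=0$ for $0<j<n$. The canonical bundle of $M$ is trivial if and only if $n$ is odd.
\end{cor}
\begin{proof}
The complete intersection $Q$ is simply connected, and $H^j(\mc O_Q)=0$ for $0<j<n$. Resolving canonical singularities changes neither these groups nor the fundamental group \cite{Ta}. The involution multiplies the residue generator of $\omega_Q$ by $(-1)^{n+1}$.
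\end{proof}

\section{The pencils}

The main result of this section is the following.

\begin{thm}\label{pencil}
Let $d\ge3$ and let $w\in v^\perp$ be exceptional. Then $M_\sigma(v,L)$ has a minimal model with a morphism to $\P^1$ whose general fiber is connected and has terminal singularities and trivial canonical bundle. This morphism has two fibers $2D$ and $2D'$, where $D$ and $D'$ are prime divisors birational to the two moduli spaces of class $v-w$ with fixed determinant.
\end{thm}

Such a class $w$ always exists: for $v_1$ as in Lemma \ref{model}, lift the class of a section of $J$ orthogonal to $\Gamma$. For $N_C$, the class $v-w$ has odd square $2g-3$, so $D$ and $D'$ are birational to $T^{[g-1]}$. For $T^{[g]}$ we can take for $w$ the class of $\mc O(-C)$, with $C^2=2g-2$. Then $v-w=(0,C,1-2g)$. This gives part (2) of the main theorem.

\subsection{Chambers}
We call \emph{roots} the following primitive vectors of $v^\perp$:
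\begin{itemize}
\item the exceptional classes in $v^\perp$;
\item the \emph{divisorial} roots $\delta=\pm\bigl(v-\frac{d}{(v,u)}u\bigr)$, where $u$ is primitive and isotropic, and either $(v,u)=1$, or $u$ is characteristic and $(v,u)=2$. They have square $-d$.
\end{itemize}
Their orthogonal hyperplanes are exactly those defined in $\Lambda_S$ by spherical classes orthogonal to $f^*v$ and by isotropic classes whose pairing with $f^*v$ is $1$ or $2$. These are the mirrors of the reflection group that governs the movable cone of $X_\sigma$ \cite[Thm.~12.3]{BM2}.

By the positive cone of $v^\perp_\R$ we mean the set of $P$ with $-v+iP\in\mc P^+$. Let $\Delta^\circ$ be any component of the complement of the mirrors in this cone, and let $\Delta$ be its closure in $v^\perp_\R$. The roots defining its walls, signed so as to be positive on $\Delta^\circ$, are \emph{simple}. We use the standard properties of reflection groups. Distinct simple roots have nonnegative pairing. A positive root is a nonnegative combination of a connected set of simple roots, and is conjugate to one of them.

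By (A), the map $P\mapsto-v+iP$ lifts to a family of stability conditions $\sigma_P$, for $P\in\Delta^\circ$. We consider objects of class $v$ and phase one. Call $P$ \emph{generic} if $P^\perp\cap\Lambda=\Z v$. Then $\sigma_P$ is generic for $v$, and we write $M_P=M_{\sigma_P}(v,L)$ and $X_P=X_{\sigma_P}$.

A semistable object of phase one has positive pairing with $v$. By \cite[Thm.~5.7]{BM2}, no wall for $f^*v$ in this family is totally semistable or divisorial. Hence the $X_P$ are birational, compatibly with the identifications $\NS(X_P)_\R=v^\perp_\R$, and $\Delta$ is their closed movable cone \cite[Lem.~10.1 and Thm.~12.3]{BM2}. On $T$ we have the following statement, which we prove by the method of \cite{NY}.

\begin{prop}\label{codim2}
The spaces $M_P$, for generic $P\in\Delta^\circ$, parametrize the same objects outside closed subsets of codimension at least two. In particular, $\theta(\Delta)\subset\ov{\Mov}(M_P)$.
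\end{prop}
\begin{proof}
Consider a wall at $P_0\in\Delta^\circ$, and the objects which become unstable on the other side, with Harder--Narasimhan factors of classes $v_1,\dots,v_l$, $l\ge2$. These classes lie in the hyperbolic space $P_0^\perp$, and $0<(v,v_i)<d$. The corresponding stack has dimension $\sum\dim\mc M(v_i)+\sum_{i<j}(v_i,v_j)$ by \cite{NY}. So by (B) its codimension is at least $\frac12\sum\gamma_i$, where
\[
\gamma_i=(v_i,v-v_i)-2\eta(v_i).
\]
Since $P_0$ is on no mirror, a primitive isotropic $u\in P_0^\perp$ with $(v,u)>0$ has $(v,u)\ge2$, and $(v,u)\ge3$ if it is characteristic. There are four cases.
\begin{itemize}
\item If $v_i=mw$ with $w$ exceptional, then $\gamma_i=m(v,w)+m^2-2\lfloor m^2/2\rfloor\ge2$.
\item If $v_i=mu$ with $u$ isotropic and ordinary, then $\gamma_i\ge2m-2\lfloor m/2\rfloor\ge2$.
\item If $v_i=mu$ with $u$ isotropic and characteristic, then $\gamma_i=m((v,u)-2)\ge1$.
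\item If $v_i^2>0$, then $v_i^2\le(v,v_i)^2/d<(v,v_i)$, so $\gamma_i\ge1$.
\end{itemize}
It remains to exclude $l=2$ with $\gamma_1=\gamma_2=1$. Here $(v_1,v_2)=3$ in the third case and $(v_1,v_2)=1$ in the fourth, so both classes fall in the same case. In the third, $v$ is a sum of two characteristic classes and lies in $2\Lambda$. In the fourth, the inequality $(v_1,v_2)^2>v_1^2v_2^2$ fails. Both are impossible.
\end{proof}

\subsection{Theta divisors}
From now on $d\ge3$. Let $w_1,\dots,w_k$ be mutually orthogonal exceptional simple roots. They define a face of $\Delta$ of codimension $k$. For $m\in\Z^k$ put $v_m=v-\sum m_iw_i$.

The classes $a$ with $a^2\ge-1$ and $0\le(v,a)\le d$ define a locally finite family of hyperplanes in the positive cone. So we can choose a rational point $P_1$ in the interior of the face such that all such classes orthogonal to $P_1$ lie in the primitive sublattice $\Z v\oplus\bigoplus\Z w_i$. Set $v'=v-\epsilon\sum w_i$, with $\epsilon>0$ small. The mirrors of exceptional classes are locally finite in the positive cone of $P_1^\perp$. Hence every nonzero $a\in P_1^\perp\cap\Lambda$ with $a^2\ge-1$ and $(v',a)\ge0$ satisfies
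\begin{equation}\label{eff}
(v,a)>0\quad\text{or}\quad a\in\{w_1,\dots,w_k\}.
\end{equation}
Take a generic $P\in\Delta^\circ$ close to $P_1$. Starting from $\sigma_P$, lift the segments from $-v+iP$ to $-v'+iP$ and from there to $-v'+iP_1$. Call their endpoints $\sigma$ and $\sigma_1$. Along the first segment only multiples of $v$ have real central charge, so $M_\sigma(v,L)=M_P$.

Let $\mc A$ be the category of $\sigma_1$-semistable objects of phase one. By \eqref{eff}, its objects of class $w_i$ are stable. So there are two of them, $E_i$ and $E_i'=E_i\otimes\omega$. By Serre duality and Riemann--Roch there are no nonsplit extensions among these $2k$ objects. Let $\mc S\subset\mc A$ be the semisimple subcategory they generate.

\begin{lemma}\label{strata}
Let $m=0$, or $k=m=1$. The $\sigma$-semistable objects of class $v_m$ are stable, and they are precisely the extensions
\[
0\to\bigoplus_i\bigl(E_i^{\oplus a_i}\oplus E_i'^{\oplus b_i}\bigr)\to F\to G\to0
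\]
in $\mc A$ such that $G$ is $\sigma_1$-stable and $F$ has no nonzero quotient in $\mc S$. Put $m'=m+a+b$. For fixed $a,b,G$ these objects form the variety $\prod_i\Gr(a_i,m'_i)\times\Gr(b_i,m'_i)$. The stratum with given $(a,b)$ has codimension at least
\[
\sum_i\bigl(m_i(a_i+b_i)+a_i^2+b_i^2\bigr)-\eta(v_{m'}).
\]
Here $\eta(v_{m'})\le1$, with equality only if all $m_i'$ are odd and $d=\sum m_i'^2$.
\end{lemma}
\begin{proof}
As $\sigma$ is close to $\sigma_1$, the $\sigma$-semistable objects of class $v_m$ lie in $\mc A$, and their stability is tested in $\mc A$. By \eqref{eff} and the choice of $P_1$, an object $F\in\mc A$ of class $v_m$ has exactly one Jordan--H\"older factor outside $\mc S$. So for any subobject, either it or its quotient is in $\mc S$. Objects of $\mc S$ have $\sigma$-phase less than one, while $F$ has phase at least one. Thus $F$ is stable if it has no nonzero quotient in $\mc S$, and unstable otherwise. In the first case its quotient by the maximal subobject in $\mc S$ is simple. This proves the first assertion.

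The groups $\Ext^1(G,E_i)$ and $\Ext^1(G,E_i')$ have dimension $(v_{m'},w_i)=m_i'$, and $F$ is determined by subspaces of dimensions $a_i$ and $b_i$. By (B), the objects $G$ depend on at most $n-\sum m_i'^2+\eta(v_{m'})$ parameters. Adding the dimensions of the Grassmannians gives the bound. Finally $v_{m'}$ is primitive, so $\eta(v_{m'})$ vanishes unless this class is isotropic and characteristic.
\end{proof}

For $F\in M_P$, the complex $R\Hom(E_i,F)$ has Euler characteristic zero and lies in degrees $0$ and $1$. By the lemma it vanishes for general $F$. Its determinant defines an effective divisor $D_i$ of class $\theta([E_i])$, supported where $a_i>0$. We define $D_i'$ in the same way from $E_i'$. The class $[E_i]-[E'_i]$ is numerically trivial and has determinant $K$. By (E) and Corollary \ref{parity}, $D_i-D_i'$ is the unique nonzero torsion class in $\Pic(M_P)$. Let $t_i$ be a rational function with divisor $2D_i-2D_i'$.

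\begin{prop}\label{kappa}
Let $x=\sum c_iw_i$ with all $c_i>0$, and let $l\le k$ be the dimension of the image of $(t_1,\dots,t_k)\colon M_P\dashrightarrow(\P^1)^k$. The Iitaka dimension of $\sum c_iD_i$ and the numerical dimension $\kappa_\sigma(\theta(x))$ both equal $l$.
\end{prop}
\begin{proof}
The Iitaka dimension is at least $l$, so we may assume $l<n$. The class $P_1$ is nef and big on $X_P$, so $\theta(P_1)$ is semiample. The morphism $h$ which it defines is birational, since by (E) it contracts no curve meeting the stratum $a=b=0$.

Let $\mu\colon W\to M_P$ resolve the $t_i$, and let $Y\subset W$ be a component of a general fiber of the map onto the image. We may assume that $t_1,\dots,t_l$ are algebraically independent, so that they take general values on $Y$. No $t_i$ takes the value $0$ or $\infty$ on $Y$. Hence a point of $\mu(Y)$ lies on $D_i$ if and only if it lies on $D_i'$. So $\mu(Y)\cap\bigcup D_i$ is contained in strata of the following kind: there is a nonempty set $I$ with $a_i,b_i\ge1$ for $i\in I$, and $a_j=b_j=0$ for $j\notin I$.

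On such a stratum the $t_j$ with $j\notin I$ are regular functions. They are therefore constant on the products of Grassmannians, and so is $h$ by (E). Thus they depend only on $G$, which varies in a family of dimension at most $n-4|I|+1$. Fixing general values of the $t_j$, for $j\le l$ and $j\notin I$, lowers this dimension by at least $l-|I|$. Consequently
\[
\dim h\Bigl(\mu(Y)\cap\bigcup D_i\Bigr)\le n-l-2=\dim Y-2 .
\]
The restriction of $\mu^*\sum c_iD_i$ to $Y$ is thus exceptional for the birational morphism $Y\to h\mu(Y)$, and has numerical dimension zero. Easy addition \cite[V.2.7]{Na} gives $\kappa_\sigma(\theta(x))\le l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pencil}]
Choose a chamber for which $w$ is simple, take $k=1$, and drop the indices. By (C) we may replace $M$ with $M_P$. Lemma \ref{strata} with $m=1$ shows that the $\sigma_1$-stable objects are dense in both moduli spaces of class $v-w$. With $m=0$, it shows that only the strata $(1,0)$ and $(0,1)$ have codimension one. So the support of $D$ is irreducible, and $F\mapsto G$ is a birational map from it to $M_\sigma(v-w,L-\det E)$.

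At a general point of $D$, the differential of the determinant is the map $\Ext^1(F,F)\to\Ext^1(E,F)$. Its cokernel embeds in $\Ext^2(G,F)$, which is dual to $\Hom(F,G\otimes\omega)=\Hom(G,G\otimes\omega)=0$. Hence $D$ is reduced. The same holds for $D'$, with the other determinant.

The pencil $t$ has no fixed part. Its Stein factorization has base $\P^1$ and is totally ramified over $0$ and $\infty$. If it were nontrivial, $t$ would be a square and $D\sim D'$, which is false.

We now use the theorem of Gongyo and Lehmann \cite[Thm.~4.3]{GL}: a projective klt pair whose log canonical divisor has $\kappa=\kappa_\sigma\ge0$ has a good minimal model. By Proposition \ref{kappa} it applies to a small multiple of $D$. As $2D$ is movable, no divisor is contracted. We obtain a minimal model of $M$ on which $t$ is a morphism. Its canonical class is $0$ or $D-D'$, and so it is trivial on the general fiber.
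\end{proof}

\begin{rem}\label{AJ}
On $T^{[g]}$ the theta divisors of $\mc O(-C)$ and $\mc O(-C-K)$ can be seen directly. They consist of the subschemes lying on a curve of $|C|$, respectively $|C+K|$, and they contain the images of the two degree $g$ Abel--Jacobi maps of \cite{Sa}. Their difference is the canonical class of $T^{[g]}$. For $g=1$ they are the half-fibers of an elliptic pencil.
\end{rem}

\section{The movable cone}

In this section $d\ge9$. We write $M=M_P$ and $X=X_P$, and identify $N^1(M)_\R$ with $v^\perp_\R$. By Proposition \ref{codim2} the choice of the generic point $P\in\Delta^\circ$ does not matter. Every $M_\sigma(v,L)$ is birational to $M$, hence isomorphic to it in codimension one. Set
\[
\mc C=\{x\in v^\perp_\R\ :\ (x,\Delta)\ge0,\ \text{ and }(x,\delta)\ge0\text{ for every simple divisorial root }\delta\}.
\]

\begin{thm}\label{cone}
We have $\ov{\Mov}(M)=\mc C$. The elements of this cone are the sums
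\begin{equation}\label{zariski}
x=P+\sum_{i=1}^kc_iw_i,
\end{equation}
where $P\in\Delta$, $c_i>0$, and the $w_i$ are exceptional simple roots orthogonal to $P$ and to each other. Moreover:
\begin{enumerate}
\item The facets of $\mc C$ containing big classes are the cones $\mc C\cap\delta^\perp$, for $\delta$ a simple divisorial root.
\item Every rational $x\in\mc C$ is semiample on a minimal model of $M$.
\item If $x\ne0$ is rational and not big, then either $P=0$ and $x$ defines the Stein factorization of $(t_1,\dots,t_k)$, or $P$ is nonzero and isotropic and $x$ defines the fibration induced by the Lagrangian fibration of class $P$ on a birational model of $X$.
\end{enumerate}
\end{thm}

\subsection{The shape of the cone}
\begin{lemma}\label{orth}
A divisorial root and an exceptional root which span a negative semidefinite plane are orthogonal. Two divisorial roots never span a negative definite plane.
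\end{lemma}
\begin{proof}
In the first case $(\delta,w)\in\frac d2\Z$ and $(\delta,w)^2\le d$. In the second,
\[
(\delta,\delta')=\pm d\Bigl(1-\frac{d\,(u,u')}{(v,u)(v,u')}\Bigr),
\]
so $|(\delta,\delta')|<d$ would give $0<d\,(u,u')<8$.
\end{proof}

\begin{lemma}\label{decomp}
The cone $\mc C$ consists of the sums \eqref{zariski}. If $x$ is rational, so are $P$ and the $c_i$. We always have $k<n$.
\end{lemma}
\begin{proof}
Such sums clearly lie in $\mc C$. Conversely, the dual of $\Delta$ is the pseudoeffective cone of $X$. The divisorial Zariski decomposition on $X$ \cite[\S4]{Bo} writes $x\in\mc C$ as $P\in\Delta$ plus a positive combination of simple roots, which are orthogonal to $P$ and have negative definite Gram matrix. It is rational if $x$ is. By Lemma \ref{orth} these roots are mutually orthogonal. A divisorial root $\delta$ cannot occur, since it would give $(x,\delta)<0$.

The signature gives $k\le10$. If $k=10$, then $v$ is a primitive vector in a positive definite unimodular lattice of rank two, so $d\ne9$. Hence $k<n$.
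\end{proof}

\subsection{Isotropic classes}
Let $\vol(x)$ be the sum of the volumes of $\theta(x)$ on the two spaces $M_P$ with determinants $L$ and $L+K$. This is a continuous function of $x$, independent of $P$. By (D) it is a constant multiple of the volume of the restriction of $x$ to $\Fix(\iota)\subset X_P$. Proposition \ref{kappa} and the bound $k<n$ give
\begin{equation}\label{volN}
\vol\Bigl(\sum c_iw_i\Bigr)=0 .
\end{equation}

\begin{lemma}\label{irrational}
If $P$ in \eqref{zariski} spans an irrational isotropic ray, then $\vol(x)=0$.
\end{lemma}
\begin{proof}
By \cite[Thm.~6.18 and Lem.~6.23]{Ma2}, there is a subgroup $O_0\subset O(v^\perp)$ of finite index which permutes the chambers, and whose elements preserving $\Delta$ come from birational automorphisms of $X$. Such an element $\gamma$ gives an isomorphism $X_{P'}\to X_{\gamma P'}$ for generic $P'$. This isomorphism commutes with $\iota$, because it does so on $H^2$ and automorphisms of manifolds of K3$^{[n]}$-type act faithfully on $H^2$ \cite{Bea,HT}. Hence $\gamma$ preserves $\vol$.

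Let $\Lambda'\subset v^\perp$ be the orthogonal complement of the $w_i$. We extend its isometries by the identity on the $w_i$. Choose $P_1\in\Delta\cap\Lambda'$ with $P_1^2>0$ and put $P(s)=P+sP_1$. As $s\to0^+$, these classes describe a geodesic ray in the hyperbolic space of $\Lambda'$. Its endpoint is not a cusp of the arithmetic group $O(\Lambda')\cap O_0$. So its image in the quotient, which has finite volume, returns infinitely often to a compact set. That is, there are $s_j\to0$ and $\gamma_j\in O(\Lambda')\cap O_0$ such that the vectors $\gamma_jP(s_j)/\sqrt{P(s_j)^2}$ stay in a compact subset of the positive cone.

This set meets finitely many chambers. Passing to a subsequence and replacing $\gamma_j$ with $\gamma_1^{-1}\gamma_j$, we may assume $\gamma_j\Delta=\Delta$. Since $P(s_j)^2\to0$, we have $\gamma_jP(s_j)\to0$. By \eqref{volN},
\[
\vol(x)=\lim\vol\Bigl(P(s_j)+\sum c_iw_i\Bigr)=\lim\vol\Bigl(\gamma_jP(s_j)+\sum c_iw_i\Bigr)=0 .\qedhere
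\]
\end{proof}

\begin{lemma}\label{rational}
Let $P\in\Delta$ be a primitive isotropic vector of $v^\perp$.
\begin{enumerate}
\item $P$ defines a Lagrangian fibration on some $X_{P'}$, and so is semiample on $M_{P'}$.
\item If $w$ is an exceptional simple root orthogonal to $P$, then $P-w$ is effective on $M$.
\item If no simple divisorial root is orthogonal to $P$, then $\vol(P)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[\S11]{BM2}, $X$ is birational to a moduli space $X'$ of twisted sheaves of class $(0,B,s)$ on a twisted Fourier--Mukai partner $(S',\alpha)$ of $S$. Here $B$ is nef, $B^2=2d$, and $P$ corresponds to a multiple of the class of a point and defines the support morphism $X'\to|B|=\P^n$. We have $X'=X_{P'}$ for a generic ample class $P'$ on $X'$. This proves (1).

The class $P-w$ is an exceptional root. It is positive on the interior of the wall $\Delta\cap w^\perp$, so it is a positive root. The simple roots in its support are orthogonal to $P$. The support is connected, so by Lemma \ref{orth} they are all exceptional or all divisorial. The same lemma excludes the second case, as $(P-w,w)=1$. Exceptional simple roots are effective, which proves (2).

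For (3) we describe $\iota$ on $X'$. The Mukai lattice of $(S',\alpha)$ has a Hodge isometry $\psi$ equal to $+1$ on the algebraic part and $-1$ on the transcendental part. It fixes the point class, so it induces an isometry of $H^2(S',\Z)$. By the Torelli theorem this comes from an involution $\iota'$ of $S'$, which preserves $\alpha$. The action of $\iota'^*$ on twisted sheaves differs from $\psi$ by the exponential of a divisor class. So $\iota'^*$, followed by tensoring with a suitable line bundle, acts as $\psi$. This functor preserves stability, and gives an automorphism of $X'$ acting on $H^2$ as $\iota$ does. It is therefore $\iota$. Hence $\iota$ covers the action of $\iota'$ on $|B|$.

If that action is nontrivial, the image of $\Fix(\iota)$ in $|B|$ has dimension less than $n$, and $\vol(P)=0$. If it is trivial, $|B|$ does not define a birational map of $S'$. Since $B^2>8$, Saint-Donat's theorem \cite{SD} gives an elliptic curve of degree $1$ or $2$ with respect to $B$. A twisted line bundle on it has an isotropic class, orthogonal to the point class, whose pairing with $(0,B,s)$ is $1$ or $2$. This gives a divisorial root orthogonal to $P$. Its support contains a simple divisorial root orthogonal to $P$, contrary to the hypothesis.
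\end{proof}

\subsection{Proof of Theorem \ref{cone}}
The exceptional simple roots are movable by Theorem \ref{pencil}. So Proposition \ref{codim2} and Lemma \ref{decomp} give $\mc C\subset\ov{\Mov}(M)$.

Let $\delta$ be a simple divisorial root. In the classification of \cite[\S5]{NY}, the wall $\Delta\cap\delta^\perp$ is of Hilbert--Chow, Li--Gieseker--Uhlenbeck or induced Li--Gieseker--Uhlenbeck type. In each case a general rational class on it defines a birational divisorial contraction of the adjacent moduli space. So the facet $\mc C\cap\delta^\perp$ contains big classes. The contracted curves cover a divisor, and their classes are positive multiples of the functional $(\cdot,\delta)$. Hence this functional is nonnegative on $\ov{\Mov}(M)$.

Now let $x$ be as in \eqref{zariski}. Suppose first that $P^2>0$. The simple roots orthogonal to $P$ are mutually orthogonal, and near $P$ they are the only ones bounding $\Delta$. If all of them are exceptional, adding their nonnegative multiples to $\Delta$ fills a neighborhood of $x$. So $x$ is interior to $\mc C$. Otherwise exactly one of them, $\delta$, is divisorial, and the same argument shows that $x$ is in the relative interior of $\mc C\cap\delta^\perp$. In either case $x$ is big.

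Next let $x$ be a boundary point of $\mc C$ which is on none of the facets $\mc C\cap\delta^\perp$. By the above, $P^2=0$. We claim that $x$ is not big. This is \eqref{volN} if $P=0$, and Lemma \ref{irrational} if the ray of $P$ is irrational. Suppose that the ray is rational. A simple divisorial root orthogonal to $P$ would be orthogonal to $x$ by Lemma \ref{orth}, so there is none. By Lemma \ref{rational}, $P$ is not big and $mP-x$ is effective for large $m$. The claim follows.

Thus the boundary of $\mc C$ lies in the boundary of $\ov{\Mov}(M)$, and the two closed convex cones coincide. The claim also gives (1), since there are only countably many roots.

Finally let $x\ne0$ be rational and not big, so that $P^2=0$. If $P=0$, Proposition \ref{kappa} applies. Otherwise $x-P$ and $mP-x$ are effective for large $m$. So $x$ has the same Iitaka fibration and numerical dimension as $P$, which is semiample on a model. This proves (3). It also shows that $\kappa=\kappa_\sigma$ for every rational class in $\mc C$. By \cite[Thm.~4.3]{GL} such a class has a good minimal model. No divisor is contracted, because the class lies in the closed movable cone. This proves (2). \qed

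\section{The birational type}

We now use the movable cone to recover the surface and the class $\lambda$. In this section $d\ge10$ is even.

\begin{thm}\label{torelli}
Let $M$ and $M'$ be moduli spaces with ordinary Mukai vectors of square $d$ on general Enriques surfaces $T$ and $T'$, with invariants $\lambda$ and $\lambda'$. They are birational if and only if there is an isomorphism $\varphi\colon T\to T'$ with $\varphi^*\lambda'=\lambda$.
\end{thm}

Call a cone \emph{round} if it is the closed positive cone of a hyperbolic quadratic form.

\begin{lemma}\label{round}
Let $\delta$ be a simple divisorial root, defined by the isotropic class $u$. The facet $\mc C\cap\delta^\perp$ is round if and only if $u$ is characteristic. In that case $\mc C=\Delta$ near the relative interior of the facet.
\end{lemma}
\begin{proof}
The orthogonal complement of $\delta$ in $v^\perp$ is $\langle v,u\rangle^\perp$. If $u$ is characteristic, this lattice is even and contains no exceptional class. By Lemma \ref{orth}, no other mirror meets its positive cone. By \eqref{zariski} the facet is the closure of this cone. Near its interior, both $\mc C$ and $\Delta$ are given by $(\cdot,\delta)\ge0$.

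If $u$ is ordinary, then $\langle v,u\rangle$ is even and unimodular. Its complement is odd and unimodular of signature $(1,9)$, so it contains two orthogonal exceptional classes $w_1,w_2$. The wall $\Delta\cap\delta^\perp$ is a chamber for the reflections in the exceptional classes of this complement, so we may assume that $w_1,w_2$ are simple. The cone they span contains no big class, so it lies in the relative boundary of the facet. The boundary of a round cone contains no two-dimensional convex cone.
\end{proof}

\begin{lemma}\label{gieseker}
Let $P_0$ be a general rational point of a round facet $\mc C\cap\delta^\perp$, and let $P\in\Delta^\circ$ be generic and close to $P_0$. Then $M_P$ is isomorphic to a moduli space $M_H(v_1,L_1)$ of slope stable sheaves of rank two, with $L_1+K\equiv\lambda \bmod 2\Pic(T)$. The contraction defined by $P_0$ has the same fibers as the morphism to the Uhlenbeck space.
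\end{lemma}
\begin{proof}
No exceptional root is orthogonal to $P_0$, so the family $\sigma_P$ extends to $P_0$. Since $d$ is even, $(v,u)=2$. By Lemma \ref{reduction}, twists and swaps take $\frac12f^*u$ to rank one, hence to $(1,0,0)$, and then to $(0,0,-1)$. They take $u$ to $-p$, and $v$ to a class $v_1$ of rank two. By (A), a further autoequivalence acting trivially on $K(T)$ moves the stability condition into the closure of the geometric chamber. None of these operations changes $\lambda$.

The pairings of $f^*v_1$ with classes in $\Lambda_S$ are even. The Jordan--H\"older factors of a skyscraper sheaf on $S$ have negative pairings with $f^*v_1$, whose sum is $-2$. So skyscraper sheaves are stable. The stability condition is therefore geometric, for a polarization $H$ determined by $P_0$, and $v_1$ is aligned with the class of a point. This is the Gieseker--Uhlenbeck wall \cite[\S8]{BM2}. On its two sides the stable objects are the twisted Gieseker stable sheaves and the derived duals of such sheaves, and S-equivalence on the wall is the Uhlenbeck relation. Taking duals preserves $\lambda$. Finally $H$ is generic and $c_1(v_1)\notin2\NS(T)$, so slope semistable sheaves are slope stable.
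\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli}]
One implication is Corollary \ref{birclass}. Conversely, a birational map $M\dashrightarrow M'$ is an isomorphism in codimension one. It identifies the movable cones and the big cones. By Theorem \ref{cone}(1) and Lemma \ref{round}, it matches the facets defined by characteristic classes. Such facets exist: in rank two the class $-p$ defines a divisorial root whose orthogonal complement is even, and this root is conjugate to a simple one.

Take $P_0$ and $P$ as in Lemma \ref{gieseker}. Their images satisfy the same hypotheses for $M'$. The induced birational map between the models on which $P$ and its image are ample is an isomorphism. We thus get
\[
M_H(v_1,L_1)\cong M_{H'}(v'_1,L'_1),
\]
respecting the fibers of the Uhlenbeck morphisms.

The fiber through $F$ has dimension $\sum_y(2l_y-1)$, where the $l_y$ are the nonzero lengths of $F^{\vee\vee}/F$ at the points $y\in T$. So the union of the one-dimensional fibers is the locus where the total length is one. Let $M^\circ\subset M_H(v_1+p,L_1)$ be the locus of vector bundles, which is nonempty by \cite{Yo}. By \cite[Lem.~9.6.1]{HL}, that union is the $\P^1$-bundle over $M^\circ\times T$ with fiber $\P(V_y)$ at $(V,y)$. We obtain an isomorphism
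\[
M^\circ\times T\cong M'^\circ\times T'
\]
compatible with these $\P^1$-bundles.

Let $(j_1,j_2)$ be its restriction to a slice $\{V\}\times T$. Writing $\mc T$ for tangent bundles, we have
\[
\mc T_T\oplus\mc O_T^{\,n-4}\cong j_1^*\mc T_{M'^\circ}\oplus j_2^*\mc T_{T'} .
\]
The bundle $\mc T_T$ is indecomposable, so by the Krull--Schmidt theorem one of the two summands on the right is trivial. As $T$ has no holomorphic one-forms, $j_1$ or $j_2$ is constant.

If $j_2$ were constant for every $V$, then $M'^\circ$ would be a product with a factor $T$. The universal cover of $M_{H'}(v_1'+p,L_1')$ would then carry a nonzero holomorphic two-form coming from $S$. Its dimension is $n-4>2$, so this contradicts Corollary \ref{parity}. Hence for some $V$ the map $j_1$ is constant, with value $V'$, and $\varphi=j_2$ is an isomorphism. Then $\P(V)\cong\varphi^*\P(V')$. So $V$ and $\varphi^*V'$ differ by a line bundle, and $L_1\equiv\varphi^*L_1'\bmod2\Pic(T)$.
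\end{proof}

\begin{cor}
Let $T$ be a very general Enriques surface and let $g\ge6$. The manifolds $N_C$ of genus $g$ fall into finitely many birational classes. There are at least $527$ if $g$ is odd, and at least $496$ if $g$ is even.
\end{cor}
\begin{proof}
These are the numbers of nonzero classes in $\NS(T)/2\NS(T)$ of square $2g-2$ modulo $4$. They form one orbit of the orthogonal group, so each contains a primitive effective class of square $2g-2$. The automorphisms of a very general $T$ act trivially on $\NS(T)/2\NS(T)$ \cite{BP}. Now apply Theorem \ref{torelli}.
\end{proof}

\end{document}
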